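# Loss of supremal character during relaxation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the weak\* relaxation of $u\mapsto\operatorname{ess\,sup}f(\nabla u)$ need not be a supremal functional, even when $f$ is the distance to a compact set. The same method gives a negative answer to Müller's question whether the sharp form of Zhang's truncation theorem holds for quasiconvex sets. It also gives a Lipschitz coercive $f$ whose supremal functional is lower semicontinuous but is not the $\Gamma$-limit of its $L^p$-approximations.

## 1. Problems and results

A *domain* is a connected open set. For a continuous coercive $f:\mathbb R^{m\times n}\to[0,\infty)$, put
$$F(u,\Omega)=\operatorname*{ess\,sup}_\Omega f(\nabla u),\qquad 
\overline F(u,\Omega)=\inf\{\liminf_k F(u_k,\Omega):u_k\overset{*}{\rightharpoonup}u\text{ in }W^{1,\infty}(\Omega;\mathbb R^m)\}.$$
For a compact set $H$ of matrices, $H^{qc}$ consists of those $A$ with $\Psi(A)\le\max_H\Psi$ for every real-valued quasiconvex $\Psi$. The set $H$ is *quasiconvex* if $H=H^{qc}$.

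### What was known

**Relaxation.** Is $\overline F$ again supremal? This is true if $\min(m,n)=1$ (Barron–Liu [BL], Prinari [P]). In the vectorial case it is known for level convex densities, including many discontinuous ones (Prinari–Zappale [PZ]). Loss of structure was known for *nonlocal* functionals of $(u(x),u(y))$, both integral [KZ] and supremal [KRZ].

**$L^p$-approximation.** Barron, Jensen and Wang [BJW] characterized weak\* lower semicontinuity of $F$ by *strong Morrey quasiconvexity*. If $f$ has linear growth from above and below, the functionals $\|f(\nabla u)\|_{L^p}$ $\Gamma$-converge, as $p\to\infty$, to the supremal functional with density
$$\mathcal Q_\infty f=\sup_p(\mathcal Q(f^p))^{1/p},$$
where $\mathcal Q$ is the quasiconvex envelope [AP, PZ]. Does strong Morrey quasiconvexity imply $\mathcal Q_\infty f=f$? Sufficient conditions for this identity are given in [CDP, AP] and compared in [RZ]. Both this problem and the relaxation problem are recorded as open in [BEZ, §3.2].

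**Truncation.** Refining a theorem of Zhang [Z], Müller [M1] proved the following for compact convex $K$. If $\int_{\mathbb R^n}\operatorname{dist}(\nabla u_k,K)\to0$, then there are Lipschitz maps $v_k$ with
$$\|\operatorname{dist}(\nabla v_k,K)\|_\infty\to0,\qquad |\{u_k\ne v_k\}|\to0 .$$
He asked whether convexity of $K$ can be replaced by quasiconvexity. The later extension [G] also assumes convexity.

### What is new

All three questions have negative answers.

**Theorem A.** Let $m\ge6$ and $n\ge2$. There is a compact $H\subset\mathbb R^{m\times n}$ such that the following holds for $f=\operatorname{dist}(\cdot,H)$ and every bounded domain $\Omega$.

1. No function $\hat f$ satisfies $\overline F(v,\Omega)=\operatorname{ess\,sup}_\Omega\hat f(x,v,\nabla v)$ for all smooth $v$.
2. There are a smooth $u$ and open sets $\Omega^\pm$ with union $\Omega$ such that $\overline F(u,\Omega^+)=\overline F(u,\Omega^-)=0<\overline F(u,\Omega)$.

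**Theorem B.** Let $m\ge6$ and $n\ge2$. There are a compact quasiconvex (even polyconvex) set $K$, a number $\varepsilon_0>0$, and uniformly Lipschitz maps $u_k$ supported in $[0,1]^n$ with $\int_{\mathbb R^n}\operatorname{dist}(\nabla u_k,K)\to0$, such that any Lipschitz maps $v_k$ with $\|\operatorname{dist}(\nabla v_k,K)\|_\infty\le\varepsilon_0$ satisfy
$$\liminf_k|\{u_k\ne v_k\}|\ge1.$$

**Theorem C.** There is $m_0$ such that for $m\ge m_0$ and $n\ge2$ there are a finite set $\mathcal X\subset\mathbb R^{m\times n}$, a matrix $P\notin\mathcal X$ and $\varepsilon_1>0$ with the following properties.

1. $P\in\mathcal X^{qc}$.
2. If $\operatorname{dist}(\nabla U,\mathcal X)\le\varepsilon_1$ a.e. in a domain, then the point of $\mathcal X$ nearest to $\nabla U$ is a.e. the same.
3. The Lipschitz coercive function
$$f=\max\{\min(\operatorname{dist}(\cdot,\mathcal X),\varepsilon_1),\ \operatorname{dist}(\cdot,\operatorname{conv}\mathcal X)\}$$
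is strong Morrey quasiconvex, and $F$ is sequentially weakly\* lower semicontinuous on every open set. However, $\mathcal Q_\infty f(P)=0<f(P)$.

We use Euclidean norms and identify $\mathbb R^{6\times2}$ with $\mathbb C^{3\times2}$. Smaller matrices are regarded as larger ones by adding zero rows and columns. Put
$$\Lambda(z)=\begin{pmatrix}z_1&0\\0&z_2\\z_3&z_3\end{pmatrix},\qquad 
T=\{\Lambda(z):|z_1|=|z_2|=1,\ z_3=z_1z_2\},\qquad K=T\cup\{0\}.$$
The torus $T$ is the complex form of Šverák's example [Š]; see [M2]. It is known that $T^{qc}=K$. Theorems A and B follow from the next result, which says that $T$ and $0$ cannot coexist.

**Theorem D.** Let $m\ge6$ and $n\ge2$. There is $\varepsilon_0\in(0,\frac14)$ with the following property. If $u$ is locally Lipschitz on a domain and $\operatorname{dist}(\nabla u,K)\le\varepsilon_0$ a.e., then either $|\nabla u|\le\varepsilon_0$ a.e. or $\operatorname{dist}(\nabla u,T)\le\varepsilon_0$ a.e.

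The dimensions are not claimed to be optimal, and $m_0$ is not explicit.

### Method

The starting point is the idea of Kreisbeck and Zappale [KZ]. The range of a field $(a(x),b(y))$ is a Cartesian product, so a pointwise constraint on it conceals a global choice. Weak limits of solutions then form a *union of solution sets*, which can be smaller than the solution set of the union. A relaxed density is ruled out by testing with a function that would require two different choices.

Such fields occur inside gradients, and we use the Cartesian principle in Lemmas 1 and 5. The new difficulty is that a continuous supremand enforces the product structure only up to a uniform error, and such errors can destroy rigidity [MŠ]. Proposition 2 overcomes this.

Lemma 3 is a discrete relative of the quasisymmetry of $\delta$-monotone maps [Ko]. The closed staircases of Section 6 are modelled on Tartar's configuration [Ta].

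We use the following standard facts [D]. Minors of gradients are weakly\* continuous. Quasiconvex functions are rank-one convex and may be tested with periodic maps.

## 2. Entire solutions

Let $L=\Lambda(\mathbb C^3)$, and write $[a,b]=a_1b_2-a_2b_1$ for $a,b\in\mathbb C^2$. For $A\in\mathbb C^{3\times2}$ with rows $A_1,A_2,A_3$, define
$$q(A)=\big([A_3,\bar A_2]-A_{11},\ \ [\bar A_1,A_3]-A_{22},\ \ [A_1,A_2]-A_{31}\big).$$
Its components are linear combinations of real entries and minors, and
$$q(\Lambda(z))=(z_3\bar z_2-z_1,\ z_3\bar z_1-z_2,\ z_1z_2-z_3).$$
Hence $K=\{A\in L:q(A)=0\}$. So $K$ is the zero set of the nonnegative, coercive, polyconvex function
$$\Phi(A)=\operatorname{dist}(A,L)+|q(A)|+(|A|-2)^+,\tag{1}$$
and is therefore quasiconvex. For larger matrices, $q$ is evaluated on the upper left block. Note also that
$$|A|=2\quad\text{and}\quad|A\nu|\ge1\qquad\text{for }A\in T\text{ and unit }\nu\in\mathbb R^2.\tag{2}$$

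For Theorem C we need a set that connects $T$ to $0$. We therefore work with
$$V=\{A\in L:|A|\le2,\ q_1(A)=q_2(A),\ q_3(A)=0\}.$$
It contains the path connected set $S=T\cup\{\Lambda(s,s,s^2):0\le s\le1\}$.

Write $g=(p,\ell)$ for the homothety $g(y)=p+\ell y$ of $\mathbb R^2$, where $\ell\in\mathbb R\setminus\{0\}$. Set $u^g=(u\circ g-u(p))/\ell$. Then $\nabla u^g=\nabla u\circ g$ and $(u^g)^h=u^{gh}$. The $\mathbb Z^2$-periodic wave
$$\omega(y)=\frac1{2\pi i}\big(e^{2\pi iy_1}-1,\ e^{2\pi iy_2}-1,\ e^{2\pi i(y_1+y_2)}-1\big)$$
has gradient in $T$. We write $B_r=B(0,r)$.

**Lemma 1.** Suppose $u_k:B_k\to\mathbb C^3$ satisfy $u_k(0)=0$ and $\|\operatorname{dist}(\nabla u_k,V)\|_\infty\to0$. Then a subsequence converges locally uniformly, either to a linear map or to $\omega^h$ for some homothety $h$.

*Proof.* By Arzelà–Ascoli and the weak continuity of minors, a subsequence converges to some $v$ with $\nabla v\in V$ a.e. in $\mathbb R^2$. Since $\nabla v\in L$, we have $\nabla v(s,t)=\Lambda(a(s),b(t),c(s+t))$ with bounded measurable $a,b,c$. For a.e. $(s,t)$,
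$$a(s)b(t)=c(s+t),\qquad a(s)(|b(t)|^2-1)=b(t)(|a(s)|^2-1).$$
If one of $a,b$ vanishes a.e., so does the other, and $v=0$.

Otherwise, integrate the first identity against a test function $\varphi(t)$ with $\int b\varphi=1$. This shows that $a$ is smooth. Likewise $b$ is smooth, and hence so is $c$. Thus $a'(s)b(t)=a(s)b'(t)$, which gives $a=a_0e^{\mu s}$ and $b=b_0e^{\mu t}$ with $a_0b_0\ne0$. Boundedness forces $\mu\in i\mathbb R$.

If $\mu=0$, then $v$ is linear. If $\mu\neq0$, the second identity forces $|a_0|=|b_0|=1$, so $v=\omega^h$ for some $h$. ∎

## 3. Waves cannot refine towards a point

All squares are axis-parallel. A map is *$\delta$-flat* on a square of side $r$ if it differs there from some affine map by at most $\delta r$.

**Proposition 2.** For every $\delta>0$ there is $\varepsilon(\delta)>0$ with the following property. Let $\Omega\subset\mathbb R^2$ be open and $\operatorname{dist}(\nabla u,V)\le\varepsilon(\delta)$ a.e. in $\Omega$. Then every point of $\Omega$ has a neighbourhood in which $u$ is $\delta$-flat on every square.

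The neighbourhood depends on $u$. The proof shows that one very fine wave propagates, and remains fine, over a region of fixed size.

### Grids

Let $\Sigma_N=\{-N,\dots,N\}^2$. For $g=(p,\ell)$, $g'=(p',\ell')$ and $e\in\mathbb Z^2$, put
$$d_e(g,g')=\frac{|p'-p-\ell e|+|\ell'-\ell|}{|\ell|}=d_e(\mathrm{id},g^{-1}g').$$
A *$\kappa$-grid of size $N$* is a family $g_a=(p_a,\ell_a)$, $a\in\Sigma_N$, with $d_{b-a}(g_a,g_b)\le\kappa$ whenever $b-a\in\Sigma_1$. Its *radius* is $D=\max_a|p_a-p_0|$.

**Lemma 3.** There is an absolute $\kappa\in(0,\frac1{100}]$ such that every $\kappa$-grid of size $N\ge1$ satisfies
$$\max_a|\ell_a|\le5DN^{-1/2},\qquad B(p_0,D/12)\subset\bigcup_a\overline B(p_a,|\ell_a|).$$

*Proof.* All $\ell_a$ have the same sign. Replacing $(p_a,\ell_a)$ by $(-p_a,-\ell_a)$ if necessary, assume they are positive. Summing along a lattice segment in a direction $e\in\Sigma_1\setminus\{0\}$ gives
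$$|p_{a+ke}-p_a-te|\le\kappa t,\qquad t=\sum_{j=0}^{k-1}\ell_{a+je}.$$
So horizontal, vertical and diagonal directions are preserved up to an angle $O(\kappa)$, whatever the length of the segment.

Define the *weight* of a horizontal (vertical) lattice segment as the increase of the first (second) coordinate of $p_a$ along it. Weights are positive and additive. The other coordinate changes by at most $1/99$ of the weight.

Cut a lattice square along a diagonal and apply the law of sines to the two image triangles. For a sufficiently small absolute $\kappa$, we find that *the weights of the four sides of any lattice square agree up to a factor $1.1$*.

A horizontal segment of length $k\le2N/3$ has an adjacent collinear segment of length $k$ in $\Sigma_N$. The two segments are sides of two lattice squares in $\Sigma_N$ with a common side. Passing to their union therefore multiplies the weight by at least $1+1.1^{-2}>\sqrt2$.

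Start with a unit segment at $a$, whose weight is at least $\ell_a/2$, and double it until its length exceeds $2N/3$. This gives $(2N/3)^{1/2}\ell_a/2\le2D$, which proves the first claim.

Let $s$ be the weight of the segment from $(0,0)$ to $(N,0)$. All sides of the four quadrants of $\Sigma_N$ have weights in $[s/1.21,\,1.21s]$. Each boundary point $a$ is reached from $0$ by a half-axis followed by part of a perpendicular side of a quadrant. Hence
$$s/2\le|p_a-p_0|_\infty\le2s\qquad\text{for boundary points }a.$$
By monotonicity along rows and columns, the upper bound holds for all $a$. So $D\le3s$, and boundary points satisfy $|p_a-p_0|\ge D/6$.

Given $x\in B(p_0,D/12)$, choose $a$ minimizing $r=|x-p_a|$. Then $a$ is not a boundary point. Choose $e\in\{(\pm1,0),(0,\pm1)\}$ with $(x-p_a)\cdot e\ge r/\sqrt2$. Minimality gives
$$2r\ell_a(2^{-1/2}-\kappa)\le2(x-p_a)\cdot(p_{a+e}-p_a)\le|p_{a+e}-p_a|^2\le(1+\kappa)^2\ell_a^2 .$$
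Thus $r\le\ell_a$. ∎

Fix this $\kappa$. For steps in $\Sigma_1$, the triangle inequality gives two rules.

* If $d_e(g,g')\le\kappa$, then $d_{-e}(g',g)\le3\kappa$.
* If $d_{e^j}(g_{j-1},g_j)\le\kappa$ for $j=1,2,3$, then $d_{e^1+e^2+e^3}(g_0,g_3)\le11\kappa<\frac14$.

### Frames

There is $\eta>0$ with the following property.

> **(∗)** If $v$ is linear or a rescaling of $\omega$, and $|v-\omega|\le4\eta$ on $B_1$, then $v=\omega^h$ for some $h$ with $d_0(\mathrm{id},h)\le\kappa$. In particular, $v$ is not linear.

Indeed, $\omega$ has positive distance from the linear maps on $B_1$. Suppose $\omega^{(p_k,\ell_k)}\to\omega$ on $B_1$, where by periodicity $p_k\in[-\frac12,\frac12]^2$. A subsequence with $|\ell_k|\to\infty$ would have limit $0$, and one with $\ell_k\to0$ would have a linear limit. Every other limit point $h$ satisfies $\omega^h=\omega$ on $B_1$, so $h=\mathrm{id}$. This proves (∗).

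Call $g$ a *frame* of $u:\Omega\to\mathbb C^3$ if $g(B_3)\subset\Omega$ and $|u^g-\omega|\le\eta$ on $B_3$.

**Lemma 4.** Given $\delta>0$, there are $\varepsilon>0$ and $M\ge1$ such that the following hold whenever $\operatorname{dist}(\nabla u,V)\le\varepsilon$ a.e. in $\Omega$ and $e\in\Sigma_1$.

**(a)** If two frames satisfy $d_e(g,g')\le\frac14$, then $d_e(g,g')\le\kappa$.

**(b)** If $g=(p,\ell)$ is a frame and $B(p,M|\ell|)\subset\Omega$, then there is a frame $g'$ with $d_e(g,g')\le\kappa$ and $d_{-e}(g',g)\le\kappa$.

**(c)** If $u$ is not $\delta$-flat on the square with centre $x$ and side $r$, and $B(x,Mr)\subset\Omega$, then there is a frame $(p,\ell)$ with $|p-x|+|\ell|\le Mr$.

*Proof.* (a) The homothety $h=g^{-1}g'$ maps $B_1$ into $B_3$ and has ratio at least $3/4$. Hence, on $B_1$,
$$|\omega^h-\omega|\le|\omega^h-(u^g)^h|+|u^{g'}-\omega|\le\tfrac83\eta+\eta\le4\eta.$$
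By (∗), $\omega^h=\omega^{h'}$ with $d_0(\mathrm{id},h')\le\kappa$. So $h$ and $h'$ have the same ratio, and their translation parts differ by an integer vector. That vector must be $e$.

Statements (b) and (c) persist when $\varepsilon$ decreases and $M$ increases. Suppose one of them fails for $\varepsilon=1/k$ and $M=k$, for every $k$. Rescale the counterexamples $u_k$ so that $g=\mathrm{id}$ in case (b), and so that $x=0$, $r=1$ in case (c). Let $v$ be a limit given by Lemma 1.

(b) We may assume that $e$ does not depend on $k$. By (∗), $v=\omega^h$ with $d_0(\mathrm{id},h)\le\kappa$. Put $g'=h^{-1}\circ(e,1)$. Then $v^{g'}=\omega$, so $g'$ is a frame of $u_k$ for large $k$. Also $d_e(\mathrm{id},g')\le3\kappa$. Part (a) and the first rule above give both required bounds, a contradiction.

(c) The limit $v$ is not linear, since otherwise $u_k$ would eventually be $\delta$-flat on the square. So $v=\omega^h$, and $h^{-1}$ is a frame of $u_k$ for large $k$. This is again a contradiction. ∎

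### Proof of Proposition 2

Take $\varepsilon(\delta)=\varepsilon$ and $M$ from Lemma 4. Suppose every neighbourhood of $x_0\in\Omega$ contains a square on which $u$ is not $\delta$-flat. By (c), there are frames $g_0=(p_0,\ell_0)$ with $|p_0-x_0|+|\ell_0|$ arbitrarily small. Fix $\rho>0$ with $B(x_0,10M\rho)\subset\Omega$, and take such a frame with $|p_0-x_0|+|\ell_0|<\rho/24$.

Regard $g_0$ as a grid of size $0$. We claim that a $\kappa$-grid of frames centred at $g_0$, of size $N$ and radius $D_N\le\rho$, extends to one of size $N+1$.

All its ratios satisfy $|\ell_a|\le5\rho$, by Lemma 3 if $N\geq1$. So (b) applies to all its frames. Let $\pi:\Sigma_{N+1}\to\Sigma_N$ be the nearest point map. For each new index $b$, obtain $g_b$ by applying (b) to $g_{\pi b}$ with $e=b-\pi b$.

If $b-a\in\Sigma_1$, then $\pi b-\pi a\in\Sigma_1$. The chain $a,\pi a,\pi b,b$ gives $d_{b-a}(g_a,g_b)\le\frac14$, and (a) improves this to $\kappa$. This proves the claim. Moreover, $D_{N+1}\le11\rho$.

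Lemma 3 gives $D_N\ge|\ell_0|\sqrt N/5$. So we eventually reach a size $N$ with
$$\rho<D_N\le11\rho .$$
Since also $D_N\le2N(1+\kappa)^N|\ell_0|$, this $N$ tends to infinity as $\ell_0\to0$.

By Lemma 3, for every $x\in B(x_0,\rho/24)$ there is a frame $g=(p,\ell)$ with
$$|x-p|\le|\ell|\le55\rho N^{-1/2}.$$
Choose $x$ at which $u$ is differentiable, and let $\ell_0\to0$. The corresponding maps $u^g$ converge uniformly on $B_3$ to a linear map, while staying within $\eta$ of $\omega$. This contradicts (∗). ∎

## 4. Proof of Theorem D

Write $(\cdot)_Q$ for the mean over $Q$. From now on $C$ denotes absolute constants.

Suppose $u$ is $\delta$-flat on a square $Q$ of side $r$. Let $\varphi$ be a component of $u$ or of $\bar u$, plus any affine function. For every Lipschitz scalar function $\psi$, and each of the four quarters $Q'$ of $Q$,
$$\big|([\nabla\varphi,\nabla\psi])_Q-[(\nabla\varphi)_Q,(\nabla\psi)_Q]\big|\le8\delta\|\nabla\psi\|_\infty,\tag{3}$$
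$$|(\nabla u)_Q-(\nabla u)_{Q'}|\le12\delta.\tag{4}$$
To see this, note that subtracting affine maps from $\varphi$ and $u$ does not change the left sides. We may thus assume $|\varphi|,|u|\le\delta r$. The estimates follow by writing the integrals of $[\nabla\varphi,\nabla\psi]$, $\nabla\varphi$ and $\nabla u$ as boundary integrals.

By compactness, there is an absolute $\gamma>0$ such that
$$|A|\le3,\quad\operatorname{dist}(A,L)+|q(A)|\le\gamma\quad\Longrightarrow\quad\operatorname{dist}(A,K)\le\tfrac14.\tag{5}$$

First let $(m,n)=(6,2)$. Take $\delta$ small, put $\varepsilon=\min(\delta,\varepsilon(\delta))$, and suppose $\operatorname{dist}(\nabla u,K)\le\varepsilon$ a.e. By Proposition 2, each point is the centre of a square $Q^0$ on all of whose subsquares $Q$ the map $u$ is $\delta$-flat.

By (3), the mean $A=(\nabla u)_Q$ satisfies $\operatorname{dist}(A,L)+|q(A)|\le C\delta\le\gamma$. So either $|A|\le\frac14$ or $|A|\ge\frac74$. The subsquares of $Q^0$ form a connected family, and $A$ depends continuously on $Q$. Hence the same alternative holds for all of them. By Lebesgue differentiation, the indicator $\chi$ of $\{|\nabla u|>1\}$ is a.e. constant on $Q^0$. It is therefore a.e. constant on the domain.

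For general $m,n$, take $\varepsilon_0=\varepsilon/2$. Fix $G\in\mathbb R^{(n-2)\times2}$ with $|G|\le1$. Restrict the first six components of $u$ to the planes $y\mapsto(y,b+Gy)$, $b\in\mathbb R^{n-2}$. For a.e. $b$, the gradient of the restriction is a.e. within $2\varepsilon_0$ of a point of $K$ nearest to $\nabla u$.

By the planar case, $\chi$ is locally constant on almost every such plane. Its distributional derivatives in the directions $(y,Gy)$ therefore vanish. As $G$ varies these directions span $\mathbb R^n$, so $\chi$ is constant. ∎

## 5. Relaxation and truncation

Put $\omega_k(x)=\omega(kx_1,kx_2)/k$. Then $\nabla\omega_k\in T$ and $\omega_k\overset{*}{\rightharpoonup}0$.

**Proof of Theorem A.** Use real coordinates. Put $\sigma=\varepsilon_0/2$ and $A_0=\sigma e_1\otimes e_2$. Let $\lambda(A)$ be the real $(1,2)$ entry of $A$, so that $\lambda=0$ on $T$ and $\lambda(A_0)=\sigma$. Define
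$$H^+=\{A+sA_0:A\in T,\ 0\le s\le1\},\qquad H^-=\{-sA_0:0\le s\le1\},\qquad H=H^+\cup H^- .$$

Suppose $F(v,\Omega)\le t<\sigma$. Then $\operatorname{dist}(\nabla v,K)\le\varepsilon_0$ a.e. By Theorem D, $\nabla v$ is a.e. within $t$ of $H^+$, or a.e. within $t$ of $H^-$. Thus
$$\lambda(\nabla v)\ge-t\ \text{ a.e. in }\Omega,\qquad\text{or}\qquad\lambda(\nabla v)\le t\ \text{ a.e. in }\Omega.\tag{6}$$
This alternative passes to weak\* limits.

After a translation, assume $B(0,3a)\subset\Omega$ with $a>0$. Choose a smooth $\phi$ with $0\le\phi'\le1$, $\phi=0$ on $(-\infty,a]$, and $\phi'=1$ on $[2a,\infty)$. Set
$$u^\pm(x)=\sigma\phi(\pm x_2)e_1,\qquad u=u^++u^-,\qquad\Omega^\pm=\Omega\cap\{\pm x_2>-a\}.$$
We have $\nabla u^-\in H^-$ and $\nabla(u^++\omega_k)\in H^+$. So $u^+$ and $u^-$ have zero relaxed energy on every open subset of $\Omega$. Since $u=u^\pm$ on $\Omega^\pm$, it follows that $\overline F(u,\Omega^\pm)=0$.

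On the other hand, $\lambda(\nabla u)$ takes each of the values $\pm\sigma$ on a nonempty open subset of $\Omega$. By (6), $\overline F(u,\Omega)\ge\sigma$. This proves part 2.

A representing density would satisfy $\hat f(x,u^\pm,\nabla u^\pm)\le0$ a.e. in $\Omega$. Then $\hat f(x,u,\nabla u)\le0$ a.e. in $\Omega$, contradicting $\overline F(u,\Omega)\ge\sigma$. This proves part 1. ∎

The same proof applies to relaxation in $L^1$ or in the uniform topology.

**Proof of Theorem B.** Let $K=T\cup\{0\}$ and
$$u_k(x)=\min\{1,\,k\operatorname{dist}(x,\mathbb R^n\setminus(0,1)^n)\}\,\omega_k(x).$$
These maps are uniformly Lipschitz. Their gradients vanish outside the cube, and lie in $T$ inside it except on a set of measure $O(1/k)$. So $\int\operatorname{dist}(\nabla u_k,K)\to0$.

By Theorem D, $\nabla v_k$ differs from $\nabla u_k$ either a.e. outside the cube or a.e. on $\{\nabla u_k\in T\}$. The gradients agree a.e. on $\{u_k=v_k\}$, so the claim follows. ∎

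We record two further consequences, again for $m\ge6$ and $n\ge2$.

**Convex integration.** Müller and Šverák [MŠ] solve $\nabla u\in\mathcal U$, for open bounded $\mathcal U$, with any linear boundary datum in the rank-one convex hull of $\mathcal U$. The quasiconvex hull cannot be used instead. Indeed, $0\in T^{qc}$, but extension by zero and Theorem D show that no Lipschitz map with zero boundary values satisfies $\operatorname{dist}(\nabla u,T)<\varepsilon_0$ a.e.

**Weak Morrey quasiconvexity.** This is the condition
$$f(A)\le\operatorname{ess\,sup}f(A+\nabla\varphi)\quad\text{for all }A\text{ and all }\varphi\in W_0^{1,\infty}((0,1)^n;\mathbb R^m).$$
It was known not to imply lower semicontinuity for general densities; see [RZ]. *It does not imply it even for continuous coercive ones.*

To see this, take $\Phi$ from (1) and choose $t_0>0$ such that $\Phi(A)\le t_0$ implies $\operatorname{dist}(A,K)\le\varepsilon_0$. Put $f=\max(\Phi,t_0)$ on $\{|A|\le1\}$ and $f=\Phi$ elsewhere. This $f$ is continuous and coercive, and the sequence $\omega_k$ shows that $F$ is not lower semicontinuous.

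Let $t=\operatorname{ess\,sup}f(A+\nabla\varphi)$. Polyconvexity gives $\Phi(A)\le t$, so $f(A)\le t$ if $t\ge t_0$. If $t<t_0$, then $A$ is within $\varepsilon_0$ of $K$, and $A+\nabla\varphi$ is a.e. within $\varepsilon_0$ of $T$ on the cube. Extend $\varphi$ by zero. Theorem D gives $|A|>1$, so $f(A)=\Phi(A)\le t$.

## 6. Proof of Theorem C

We construct $\mathcal X$ in $\mathbb R^{m_0\times2}$. Adding zero rows and columns preserves the proof of part 1. It also preserves part 2, with $\varepsilon_1$ halved, by the slicing argument of Section 4.

The constants $C$ below do not depend on $\delta$ or on the graph we construct. Fix $\delta$ so small that each occurring $C\delta$, and also $12\delta$, is less than $\min(\gamma,\frac1{100})$. Put $\varepsilon=\min(\delta,\varepsilon(\delta))$.

### Construction and proof of part 1

Interpolate $\omega$ on a fine periodic triangulation. This gives a periodic piecewise affine map whose gradient takes values $Y_1,\dots,Y_J$, all within $\varepsilon/20$ of $T$.

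Since $S$ is path connected, there is an even $N\ge4$ such that for each $\alpha\le J$ there is a chain
$$Y_\alpha=Z^\alpha_0,\ Z^\alpha_1,\ \dots,\ Z^\alpha_N=0$$
within $\varepsilon/20$ of $S$, with steps of length at most $\varepsilon/20$.

Form a directed graph from $J$ directed cycles of length $N$ that have exactly one vertex $o$ in common. Label the $s$-th arc of cycle $\alpha$ by $(Z^-,Z^+)=(Z^\alpha_{s-1},Z^\alpha_s)$. If this arc ends at a vertex $i\ne o$, put $Z_i=Z^\alpha_s$.

Let $I$ be the vertex set and $m_0=6+|I|$. The graph is bipartite. So we can choose pairwise nonparallel unit vectors $\nu_i\in\mathbb R^2$, $i\in I$, with $|[\nu_i,\nu_j]|\ge\frac12$ for adjacent $i,j$.

Identify $w\in\mathbb R^I$ isometrically with the matrix whose rows are $w_i\nu_i$. Then pairs $(Z,w)\in\mathbb C^{3\times2}\times\mathbb R^I$ are matrices in $\mathbb R^{m_0\times2}$. Let $(\mathbf e_i)$ be the standard basis of $\mathbb R^I$.

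For each arc $i\to j$, write $Z^+-Z^-=a\otimes\nu_j+b\otimes\nu_i$, where $|a|,|b|\le\varepsilon/10$. Define
$$X=(Z^--a\otimes\nu_j,\ \mathbf e_i-\mathbf e_j),\qquad X'=(Z^+-2b\otimes\nu_i,\ 2\mathbf e_i+\mathbf e_j).$$
Let $\mathcal X$ consist of all these matrices, and let $P=(0,\mathbf e_o)$.

The first components of points of $\mathcal X$ are within $\varepsilon/4$ of $V$. Their second components are distinct integer vectors, forming a set $E$ that does not contain $\mathbf e_o$.

Let $\Psi$ be quasiconvex with $\Psi\le0$ on $\mathcal X$. For an arc $i\to j$, put $W=(Z^-+a\otimes\nu_j,\mathbf e_i+\mathbf e_j)$. Then
$$(Z^-,\mathbf e_i)=\tfrac12X+\tfrac12W,\qquad W=\tfrac12X'+\tfrac12(Z^+,\mathbf e_j),$$
and both splittings are along rank-one segments. Hence $\Psi(Z^-,\mathbf e_i)\le\frac14\Psi(Z^+,\mathbf e_j)$. Testing with the periodic map, and then going round the cycles, gives
$$\Psi(P)\le\max_\alpha\Psi(Y_\alpha,\mathbf e_o)\le4^{-N}\Psi(P).$$
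So $\Psi(P)\le0$, and $P\in\mathcal X^{qc}$.

### Proof of part 2

The idea is that a nontrivial solution must go round the cycles at finer and finer scales. At $o$ this requires a wave, and Proposition 2 excludes waves at small scales.

By a *line* we mean one of the sets $\Gamma_{ij}=\mathbf e_i+\mathbb R\mathbf e_j$, where $i,j$ are adjacent in either order. Each line contains exactly one point of $E$. Distinct lines meet only at the *junctions* $\mathbf e_i$ and $\mathbf e_i+\mathbf e_j$. The lines through $\mathbf e_i$ are the $\Gamma_{ij}$. Those through $\mathbf e_i+\mathbf e_j$ are $\Gamma_{ij}$ and $\Gamma_{ji}$.

**Lemma 5.** Suppose $v_k:B_k\to\mathbb R^I$ satisfy $v_k(0)=0$ and $\|\operatorname{dist}(\nabla v_k,E)\|_\infty\to0$. Then a subsequence converges locally uniformly to a map whose gradient lies a.e. in a single line.

*Proof.* On $E$ we have
$$w_iw_j=0\quad(i\ne j\text{ nonadjacent}),\qquad\sum_iw_i-\sum_{i\to j}w_iw_j=1.$$
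For $i\neq j$, the product $w_iw_j$ is a constant multiple of a minor. So the gradient of a limit has rows $w_i(x)\nu_i$ that satisfy the same identities.

Each $w_i$ depends only on $x\cdot\nu_i$. For $i\ne j$, the essential range of $(w_i,w_j)$ is therefore the Cartesian product of the two essential ranges. Hence the indices with $w_i\not\equiv0$ are pairwise adjacent. The graph has no triangles, so these indices belong to one adjacent pair $\{i,j\}$.

The second identity now reads $(1-w_i)(1-w_j)=0$. By the product structure, one of the factors vanishes identically. ∎

Suppose part 2 fails for every $\varepsilon_1\in(0,\frac14)$. Then there are maps $U_k=(u_k,v_k)$ on domains $\Omega_k$, and points $x_k\in\Omega_k$, such that:

* $\|\operatorname{dist}(\nabla U_k,\mathcal X)\|_\infty\to0$;
* the point of $\mathcal X$ nearest to $\nabla U_k$ is not a.e. constant in any neighbourhood of $x_k$.

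For large $k$, Proposition 2 applies to $u_k$. Choose a square $Q_k^0$ centred at $x_k$ on all of whose subsquares $u_k$ is $\delta$-flat. Take it so small that its distance from the complement of $\Omega_k$ exceeds $k$ times its side.

Let $R$ be the set of all subsequential limits of $(\nabla U_k)_{Q_k}$, for squares $Q_k\subset Q_k^0$. It is a compact subset of $\operatorname{conv}\mathcal X$. In particular, its points $(Z,w)$ satisfy $|Z|\le3$, $\operatorname{dist}(Z,L)\le\varepsilon$ and $|w_i|\le2$. Let $R'$ be the projection of $R$ to the second component.

The means of $\nabla v_k$ over subsquares of $Q_k^0$ form a connected set that comes close to two different points of $E$. Therefore
$$R'\not\subset E.\tag{7}$$
Rescaling $Q_k$ to the unit square and applying Lemma 5 gives the following.

> **(∗∗)** Along a subsequence, the means of $\nabla v_k$ over $Q_k$ and over its four quarters converge to points of one common line.

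In particular, $R'$ lies in the union of the lines.

**Step 1: the two components are coupled.** *Let $(Z,w)\in R$ with $w_o\ne0$. Then*
$$\operatorname{dist}(Z,K)\le\tfrac14.\tag{8}$$
*If also $|w_i|\ge\frac14$ for a neighbour $i$ of $o$, then*
$$|Z|\le\tfrac14\ \text{ if }i\to o,\qquad|Z|\ge\tfrac74\ \text{ if }o\to i.\tag{9}$$

Put $c_o=0$, and $c_i=q(Z_i)$ for $i\ne o$. Since $q=0$ on $K$, we have $|c_i-c_j|\le C\varepsilon$ for all adjacent $i,j$. The function
$$\Theta(w)=\sum_ic_iw_i-\sum_{i\to j}c_iw_iw_j$$
extends to all matrices as a linear combination of entries and minors. It is affine on each line, and $|\Theta(\mathbf e_i+t\mathbf e_j)-c_i|\le C\varepsilon|t|$ on $\Gamma_{ij}$. Consequently $|q(Z)-\Theta(w)|\le C\varepsilon$ on $\mathcal X$.

Suppose $(\nabla U_k)_{Q_k}\to(Z,w)$. By Lemma 5, weak continuity of minors, and the affinity of $\Theta$ on lines, $(\Theta(\nabla v_k))_{Q_k}\to\Theta(w)$ along a subsequence. By (3), $(q(\nabla u_k))_{Q_k}$ is within $C\delta$ of $q((\nabla u_k)_{Q_k})$. Hence
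$$|q(Z)-\Theta(w)|\le C\delta\quad\text{on }R.$$
If $w_o\ne0$, then $w$ lies on some $\Gamma_{oi}$ or $\Gamma_{io}$, so $|\Theta(w)|\le C\varepsilon$. Now (5) gives (8).

Next let $i\ne o$. On $\mathcal X$ we have $|w_i(Z-Z_i)\nu_i^\perp|\le C\varepsilon$, because $w_i=0$ unless the point comes from an arc with endpoint $i$. Up to sign, the components of this vector are the brackets of the rows of $Z-Z_i$ with the row $w_i\nu_i$. By (3),
$$|w_i|\,|(Z-Z_i)\nu_i^\perp|\le C\delta\quad\text{on }R.$$
If $i\to o$, then $|Z_i|\le\varepsilon$. If $o\to i$, then $\operatorname{dist}(Z_i,T)\le\varepsilon$. Together with (2) and (8), this gives (9).

**Step 2: points outside $E$ split.** *Let $(Z,w)\in R$ with $w\notin E$. There are $(Z',w'),(Z'',w'')\in R$ such that $w$ lies strictly between $w'$ and $w''$ on a line. They can be chosen so that:*

* *if $w=\mathbf e_o$, then $|w'-w|,|w''-w|\ge\frac14$;*
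* *if $w_o=1$ and $|Z|\le\frac14$, then $|Z'|,|Z''|\le\frac12$.*

Choose $\tau\in(0,\frac14]$ smaller than the distance from $w$ to $E$ and to every line not containing $w$. For $w=\mathbf e_o$, take $\tau=\frac14$.

Let $(\nabla U_k)_{Q_k}\to(Z,w)$. Select the maximal dyadic subsquares $Q$ of $Q_k$ with $|(\nabla v_k)_Q-w|>\tau$. For large $k$ they are proper subsquares, and by Lebesgue differentiation they cover almost all of $Q_k$. Along a subsequence, the probability measures
$$\mu_k=\sum_{Q\text{ selected}}\frac{|Q|}{|Q_k|}\,\delta_{(\nabla U_k)_Q}$$
converge to a probability measure $\mu$ on $R$ with barycentre $(Z,w)$.

Each $(Z',w')\in\operatorname{supp}\mu$ is a limit of means over selected squares, so $|w'-w|\ge\tau$. The means of $\nabla v_k$ over their parents are within $\tau$ of $w$. By (∗∗) and the choice of $\tau$, the point $w'$ lies on a line through $w$.

The lines through $w$ are parallel to distinct coordinate axes. Since the barycentre is $w$, any one of them that carries mass carries mass on both sides of $w$. This proves everything except the last bullet.

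Now suppose $w_o=1$ and $|Z|\le\frac14$. By (8) and the definition of $R$, for large $k$ every subsquare $Q\subset Q_k$ satisfies
$$|(\nabla v_k)_Q-w|\le\tfrac14\quad\Longrightarrow\quad|(\nabla u_k)_Q|\notin[\tfrac13,1].$$
This applies to all proper dyadic ancestors of selected squares. The quantity $|(\nabla u_k)_Q|$ is less than $\frac13$ at $Q=Q_k$, and by (4) it changes by at most $12\delta$ per generation. So it stays below $\frac13$ on these ancestors, and is at most $\frac12$ on selected squares. This proves the last bullet.

**Step 3: the contradiction.** By Step 2, the extreme points of the intersection of $R'$ with a line are junctions or points of $E$. Thus, for each arc $i\to j$, whenever the following sets are nonempty,
$$\begin{aligned}
&\{t:\mathbf e_i+t\mathbf e_j\in R'\}\ \text{ has its minimum and maximum in }\{-1,0,1\},\\
&\{t:\mathbf e_j+t\mathbf e_i\in R'\}\ \text{ has its minimum and maximum in }\{0,1,2\}.
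\end{aligned}\tag{10}$$
Each line contains only one point of $E$, so by (7) the set $R'$ contains a junction. Junctions propagate forwards:

* Suppose $\mathbf e_i\in R'$. Step 2 gives a line $\Gamma_{ij}$ on which both negative and positive parameters occur. By (10), $i\to j$ and $\mathbf e_i+\mathbf e_j\in R'$.
* Suppose $i\to j$ and $\mathbf e_i+\mathbf e_j\in R'$. By (10), the line given by Step 2 must be $\Gamma_{ji}$. A parameter less than $1$ occurs on it, so $\mathbf e_j\in R'$.

Following the arcs, we find an arc $i\to o$ with $\mathbf e_o+\mathbf e_i\in R'$. Let $t$ be the least number such that
$$(Z,\mathbf e_o+t\mathbf e_i)\in R\quad\text{for some $Z$ with }|Z|\le\tfrac14 .$$
By (9), (10) and compactness, $t$ exists and lies in $[0,1]$.

Suppose $t>0$. Then Step 2 splits this point along $\Gamma_{oi}$; for $t=1$ this is the second bullet above. We obtain a smaller parameter with $|Z'|\le\frac12$, hence with $|Z'|\le\frac14$ by (8). This contradicts minimality.

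So $t=0$. Step 2 now gives a point $(Z',\mathbf e_o+s\mathbf e_j)\in R$ with $s\le-\frac14$ and $|Z'|\le\frac12$. By (10), $o\to j$. But then (9) gives $|Z'|\ge\frac74$. This contradiction proves part 2, with some $\varepsilon_1<\frac14$.

### Proof of part 3

For every bounded domain $\Omega$ and every $U\in W^{1,\infty}(\Omega;\mathbb R^m)$,
$$f((\nabla U)_\Omega)\le F(U,\Omega).\tag{11}$$
For the convex term of $f$ this is Jensen's inequality. For the other term it is trivial if $t=F(U,\Omega)\ge\varepsilon_1$. If $t<\varepsilon_1$, part 2 places $\nabla U$, and hence its mean, in a closed ball of radius $t$ about one point of $\mathcal X$.

Apply (11) on small balls, pass to a weak\* limit, and use Lebesgue differentiation. This gives sequential weak\* lower semicontinuity on every open set.

Since $f$ is $1$-Lipschitz, (11) on the unit cube $Q$ also gives
$$f(A)\le\operatorname*{ess\,sup}_Qf(A+\nabla\varphi)+2n\max_{\partial Q}|\varphi|$$
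for every Lipschitz $\varphi$. This is a quantitative form of the strong Morrey quasiconvexity of [BJW].

Finally, for each $p\in[1,\infty)$, the function $\mathcal Q(f^p)$ is quasiconvex, nonnegative and zero on $\mathcal X$. By part 1 it vanishes at $P$. Hence $\mathcal Q_\infty f(P)=0$, whereas $f(P)=\varepsilon_1>0$. ∎
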